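\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\wF}{\widetilde{\mathcal F}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp weights and internal modes for 1D NLS]{Asymptotic stability of solitary waves for one dimensional NLS: the sharp weight and the obstruction from internal modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider solitary waves of the nonlinear Schr\"odinger equation on the line, cubic terms being allowed. If the linearized operator has no internal mode and no threshold resonance, we prove full asymptotic stability, with modified scattering, for perturbations which are small in $L^{2,s}$ for any $s>\frac12$. No derivative is needed if the nonlinearity is at most quintic, and the decay estimate fails for $s=\frac12$. If there are internal modes, the same conclusion holds after adjusting finitely many parameters in the data. Without this adjustment it is false in general, even under the Fermi golden rule: we construct a smooth nonlinearity for which arbitrarily small Schwartz perturbations make the solitary wave emit waves that never disperse.
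\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The equation and its solitary waves}
This article is about the equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tv+\partial_x^2v+F'(|v|^2)v=0,\qquad v(0)=v_0,\qquad x\in\R,
\end{equation}
which is the complex conjugate of the one in \cite{CG}. The real function $F$ is smooth on $[0,\infty)$, with $F(0)=F'(0)=0$, and we set $L=F''(0)$. We assume that, for $\omega$ near some $\omega_0>0$, the equation $\Phi''-\omega\Phi+F'(\Phi^2)\Phi=0$ has a smooth family $\Phi_\omega$ of even, positive, exponentially decaying solutions. For $\alpha=(\omega,p,y,\gamma)$ let
$$S_\alpha(x)=e^{i(p(x-y)+\gamma)}\Phi_\omega(x-y).$$
Then $S_{\alpha(t)}$ solves \eqref{NLS} if $\Mod:=(\dot\omega,\dot p,\dot y-2p,\dot\gamma-\omega-p^2)$ vanishes. \emph{Full asymptotic stability} means that nearby solutions split into one solitary wave and a radiation which decays uniformly on the whole line.

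\subsection{Spectrum of the linearized operator}
Acting on $(u,\bar u)$, the linearization at $\Phi=\Phi_\omega$ is
\begin{equation}\label{H}
\mathcal H=\begin{pmatrix}-\partial_x^2+\omega-V_+&-V_-\\V_-&\partial_x^2-\omega+V_+\end{pmatrix},\qquad V_-=F''(\Phi^2)\Phi^2,\quad V_+=F'(\Phi^2)+V_-.
\end{equation}
Its essential spectrum is $\R\setminus(-\omega,\omega)$. Nonzero eigenvalues in $(-\omega,\omega)$ are called internal modes. The following hypotheses are made at $\omega=\omega_0$ only.
\begin{itemize}
\item[(H1)] $\frac{d}{d\omega}\int\Phi_\omega^2>0$.
\item[(H2)] $\mathcal H$ has no embedded eigenvalue, and $\mathcal Hf=\omega f$ has no nonzero bounded solution.
\item[(H3)] $\mathcal H$ has no internal mode.
\end{itemize}
Under (H1) the spectrum is real, the generalized kernel is spanned by the four derivatives $\partial_\alpha S_\alpha$, and the linearized energy is coercive on its symplectic complement \cite{We,BP}. See \cite{CGP} for the absence of embedded eigenvalues.

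\subsection{Earlier results}
Full asymptotic stability goes back to Buslaev and Perelman \cite{BP}, for nonlinearities vanishing to high order; see also Krieger and Schlag \cite{KS}. Collot and Germain \cite{CG} allowed a cubic term. Under (H1)--(H3) they obtained $t^{-1/2}$ decay and modified scattering for perturbations small in $H^1\cap L^{2,1}$, where $\|u\|_{L^{2,s}}=\|\jx^su\|_{L^2}$. The purely cubic equation, which has a resonance, was treated in the same space by Li and L\"uhrmann \cite{LL} and Li \cite{Li}. As far as we know, the range $s>\frac12$ had been reached near a solitary wave only for that equation, by inverse scattering \cite{CP}.

Internal modes are damped by radiation when the Fermi golden rule holds \cite{SW,BS}. This gives full asymptotic stability for very flat nonlinearities \cite{BS}, and stability on compact sets for nearly cubic ones \cite{Ma,CM}. For Klein--Gordon equations, Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} recently obtained decay on the whole line with an internal mode and a quartic term. The case of a cubic term is left open in \cite{CG,CDKP}. Small solitons obstruct uniform decay for perturbations in $H^1$, but they are large in $L^{2,1}$, and weighted norms are expected to exclude them \cite{Ma,Ge}.

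\subsection{Main results}
We use the growth condition
\begin{equation}\tag{G}\label{G}
|F''(r)|+r|F'''(r)|\lesssim1+r,
\end{equation}
which covers the cubic-quintic equation. Solutions are taken in $C_tL^2\cap L^4_{t,\loc}L^\infty$.

\begin{theorem}\label{thm1}
Assume \textup{(H1)--(H3)} and \eqref{G}. Let $\frac12<s\le1$ and $0<\nu<s-\frac12$. If $v_0=\Phi_{\omega_0}+u_0$ and $\eps=\|u_0\|_{L^{2,s}}$ is small enough, then $v$ exists for all $t\ge0$, and $v(t)=S_{\alpha(t)}+w(t)$ for $t\ge1$, with the following properties.
\begin{itemize}
\item[(i)] \emph{Asymptotic stability.} We have $\|w(t)\|_{L^\infty}\lesssim\eps t^{-1/2}$ and, for some $\alpha_\infty=(\omega_\infty,p_\infty,y_\infty,\gamma_\infty)$,
\begin{gather*}
|\omega-\omega_\infty|+|p-p_\infty|\lesssim\eps^2t^{-1-\nu},\\
|y-2p_\infty t-y_\infty|+|\gamma-(\omega_\infty+p_\infty^2)t-\gamma_\infty|\lesssim\eps^2t^{-\nu}.
\end{gather*}
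\item[(ii)] \emph{Modified scattering.} There is $W$ with $\|W\|_{L^2\cap L^\infty}\lesssim\eps$ such that
$$\big\|e^{it\xi^2}\widehat w(t)-e^{i\frac L2|W|^2\log t}W\big\|_{L^2\cap L^\infty}\lesssim\eps t^{-\nu/2}.$$
\item[(iii)] \emph{Continuity.} The map $u_0\mapsto(\alpha_\infty,W)$ is continuous from $L^{2,s}$ to $\R^4\times(L^2\cap L^\infty)$.
\end{itemize}
Without \eqref{G}, the same holds with $H^1\cap L^{2,s}$ in place of $L^{2,s}$. Finally, the estimate $\|w(t)\|_{L^\infty}\lesssim\eps t^{-1/2}$ is false for $\eps=\|u_0\|_{H^1\cap L^{2,1/2}}$, however $\alpha(t)$ is chosen.
\end{theorem}

For the data of \cite{CG} every $\nu<\frac12$ is admissible, instead of some small $\nu$. We do not revisit the $H^1$ continuity of the profile stated there.

One would then like to remove (H3). Let $E$ be the finite dimensional real space of those $u$ for which $(u,\bar u)$ is a combination of eigenfunctions of internal modes.

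\begin{theorem}\label{thm2}
Assume \textup{(H1)}, \textup{(H2)} and \eqref{G}, and let $s,\nu$ be as above. If $\eps=\|u_0\|_{L^{2,s}}$ is small enough, there is $e\in E$ with $\|e\|\lesssim\eps$ such that the solution with data $\Phi_{\omega_0}+u_0+e$ satisfies \textup{(i)} and \textup{(ii)}.
\end{theorem}

The natural conjecture is that, under the Fermi golden rule, the correction $e$ is unnecessary, at least if one only asks that $\|w(t)\|_{L^\infty}\to0$. This conjecture is false.

\begin{theorem}\label{thm3}
There is a smooth $F$, with $F''(0)>0$ and satisfying \eqref{G}, with the following properties at $\omega_0=1$. Hypotheses \textup{(H1)} and \textup{(H2)} hold. The internal modes are one simple pair $\pm\lambda$, with $\frac12<\lambda<1$, and the Fermi golden rule \eqref{FGR} holds. There are an even Schwartz function $\zeta$ and $c>0$ such that, for $0<\eps\le c$ and every even $u_1$ with $\|u_1\|_{H^1}\le\eps^2$, the solution with data $\Phi_1+\eps\zeta+u_1$ satisfies
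\begin{equation}\label{nodecay}
\|v(t)\|_{L^\infty(|x|\ge ct)}\ge c\eps^2\qquad\text{for all }t\ge c^{-1}\eps^{-2}.
\end{equation}
\end{theorem}

These solutions stay $O(\eps)$ close to the orbit of $\Phi_1$, which sits at the origin. So full asymptotic stability fails, and it fails in every weighted Sobolev space.

\subsection{Challenges and ideas of the proof}
\emph{Weighted estimates.} The distorted Fourier transform is only used for linear estimates. We transfer the norm of the distorted profile to a norm in physical space, built on $x+2it\partial_x$, in which the cubic term is harmless. Flat and distorted vector fields were compared for scalar potentials in \cite{CGV,St,KSW}. The pointwise bound then follows from the flat argument of Hayashi and Naumkin \cite{HN}.

\emph{Modulation.} We measure local decay in $L^2_t$, as in \cite{Mi}, but with a weight $t^a$ for $a<\frac s2+\frac14$. The parameters converge as soon as $a>\frac12$, which is possible exactly when $s>\frac12$. No analysis of resonances is needed. As in \cite{BP,CG}, we linearize at a soliton fixed by the final time.

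\emph{Emission.} An internal mode of size $\eps$ radiates a wave train of height $\eps^2$ and length $\eps^{-2}$. This is the scaling of a cubic soliton, so the train is not small in the critical sense. We take $F'(r)=Lr$ for small $r$, with $L$ large. The train then carries an eigenvalue of the Zakharov--Shabat operator \cite{ZS}, and the Lax pair, valid away from the solitary wave, shows that this eigenvalue survives forever. That boundary data can generate solitons on a half-line was observed by Fokas and Its \cite{FI}.

\subsection{Perspectives}
We do not treat threshold resonances, nor the uniqueness of $e$ in Theorem \ref{thm2}. Theorem \ref{thm3} concerns a specially built $F$. It does not decide what happens for the cubic-quintic equation, and it does not resolve the emitted wave into individual solitons.

\subsection{Organization of the article}
Sections \ref{sec:dft} and \ref{sec:lin} contain the linear theory. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec:eq}--\ref{sec:end}, and Theorem \ref{thm3} in Sections \ref{sec:emit} and \ref{sec:lax}.

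\section{Notations}
We view $G(v)=F'(|v|^2)v$ as a map of $\R^2$, and set $\mathcal Lu=(-\partial_x^2+\omega)u-DG(\Phi_\omega)u$ and $\Omega=\omega+\xi^2$. The Fourier transform is unitary. Let $J_t=x+2it\partial_x$, and for $t\ge1$
$$\|u\|_{\loc}=\|\jx^{-4}u\|_2,\qquad\|u\|_\pm=\|\jx^{\pm4}u\|_{H^1},\qquad\|u\|_{X^1_t}=\|u\|_2+\|J_tu\|_2+t\|u\|_{\loc}.$$
Note that $t\|u\|_-\lesssim\|u\|_{X_t^1}\lesssim t\|u\|_+$. Let $D^1=\{h\in H^1(\R):h(0)=0\}$. For $\frac12<s<1$, we define by real interpolation $X^s_t=(L^2,X^1_t)_{s,2}$ and $D^s=(L^2,D^1)_{s,2}$. Then, uniformly in $t\ge1$,
\begin{equation}\label{emb}
\|e^{-it\partial_x^2}u\|_{L^{2,s}}+t^s\|u\|_{\loc}\lesssim\|u\|_{X^s_t}\lesssim t^s\|u\|_+.
\end{equation}
We also use the Christ--Kiselev lemma \cite{CK}: if an integral operator in time is bounded from $L^q_t$ to $L^{q_1}_t$ (Banach valued) with $q<q_1$, then so is its restriction to $\tau<t$.

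\section{The distorted Fourier transform}\label{sec:dft}
We quote the following from \cite[Sections 5--6]{KS}, in the refined form of \cite[Section 5]{CG}. Here $\chi_++\chi_-=1$ are smooth, $\chi_+$ vanishes for $x\le-1$, and $\chi_-(x)=\chi_+(-x)$.

\begin{proposition}\label{dft}
Let $\mathcal H$ be of the form \eqref{H}, with real even potentials whose derivatives of every order are $O(e^{-\beta|x|})$, and assume \textup{(H2)}. There is a solution $\psi=(\psi_1,\psi_2)$ of $\mathcal H\psi=\Omega\psi$ with $\psi(x,-\xi)=\psi(-x,\xi)$ and $\psi(x,0)=0$, such that for $\xi\ge0$
\begin{equation}\label{psi}
\psi=\big[\chi_+\mathsf T(\xi)e^{ix\xi}+\chi_-(e^{ix\xi}+\mathsf R(\xi)e^{-ix\xi})\big](1,0)+\sum_\pm m^\pm(x,\xi)e^{\pm ix\xi}.
\end{equation}
All derivatives of $\mathsf T,\mathsf R$ are bounded, $|\mathsf T+\mathsf R|=1$, and $|\partial_x^j\partial_\xi^lm^\pm|\lesssim e^{-\beta|x|}$ after decreasing $\beta$. Set
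\begin{gather*}
[R_1,R_2](\xi)=\frac1{\sqrt{2\pi}}\int(R_1\overline{\psi_1}+R_2\overline{\psi_2})\,dx,\\
\wF u=\tilde u=[u,-\bar u],\qquad\wF^{-1}h=\frac1{\sqrt{2\pi}}\int(h\psi_1+\overline{h\psi_2})\,d\xi.
\end{gather*}
Then $\wF^{-1}\wF$ is the projection $P_e$ on the essential spectrum, $\wF P_e=\wF$, and $\wF(i\mathcal Lu)=i\Omega\tilde u$.
\end{proposition}

The last formulas are the first components of the vector formulas in those papers, applied to $(u,\bar u)$. The function $\psi$ is built from Volterra equations and from the inverse of a Wronskian matrix. The invertibility of this matrix for real $\xi$ is equivalent to (H2); it is automatic for large $\xi$, and it extends to small complex $\xi$. All these objects depend continuously on $\omega$ and on the potentials, in the seminorms $\sup e^{\beta|x|}|\partial_x^jV_\pm|$. Hence, under small perturbations, (H2) persists, no eigenvalue emerges from the essential spectrum, $\psi$ varies continuously, and all bounds are uniform. In particular our hypotheses hold for $\omega$ near $\omega_0$.

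Write \eqref{psi} as $\psi=\sum_\pm A^\pm e^{\pm ix\xi}$. Then $\partial_xA^\pm$ and $A_2^\pm$ decay exponentially in $x$, and $A^++A^-=0$ at $\xi=0$. For $j=0,1$,
\begin{equation}\label{vanish}
|\xi^{-1}\partial_x^j\psi|\lesssim\jx,\qquad|\partial_\xi(\xi^{-1}\partial_x^j\psi)|\lesssim\jx^2,
\end{equation}
with an extra exponentially decaying factor for $\psi_2$.

\begin{lemma}\label{kernel}
Let $b(x,\xi)$ be bounded, with $\int\sup_\xi|\partial_xb|\,dx<\infty$. Then $h\mapsto\int be^{\pm ix\xi}h\,d\xi$ is bounded on $L^2$, and $\|\int be^{\pm ix\xi-it\xi^2}h\,d\xi\|_{L^6_{t,x}}\lesssim\|h\|_2$.
\end{lemma}
\begin{proof}
Write $b(x,\xi)=b(-\infty,\xi)+\int\mathbf 1_{x>x'}\partial_xb(x',\xi)\,dx'$. Then apply Minkowski's inequality, followed by Plancherel's theorem or the free Strichartz estimate.
\end{proof}

In particular $\wF$ and $\wF^{-1}$ are bounded on $L^2$.

\section{Linear estimates}\label{sec:lin}
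Let $\frac12<s<1$. By symmetry we only consider $\xi>0$ in the proofs. The two terms in $\wF^{-1}$ are estimated separately, so a time dependent phase in front of $h$ is irrelevant.

\subsection{The vector field}
\begin{lemma}\label{vf}
For $t\ge1$, $\ \|\wF^{-1}(e^{-it\Omega}h)\|_{X^s_t}\lesssim\|h\|_{D^s}$ and $\|e^{it\Omega}\tilde u\|_{D^s}\lesssim\|u\|_{X^s_t}$.
\end{lemma}
\begin{proof}
By interpolation it suffices to treat $s=1$. If $h(0)=0$ and $B(x,0)=0$, then
\begin{equation}\label{ibp}
t\int_0^\infty e^{-it\xi^2}hB\,d\xi=\frac1{2i}\int_0^\infty e^{-it\xi^2}\partial_\xi\Big(h\frac B\xi\Big)\,d\xi.
\end{equation}
Take for $B$ any of $\jx^{-4}\psi$, $\psi_2$, $\partial_x\psi_2$ and $\sum_\pm\partial_xA^\pm e^{\pm ix\xi}$. The kernels $B/\xi$ and $\partial_\xi(B/\xi)$ are Hilbert--Schmidt for $\xi\le1$, and are covered by Lemma \ref{kernel} for $\xi\ge1$. So \eqref{ibp} is $O(\|h\|_{H^1})$ in $L^2$. This bounds the local part of the $X^1_t$ norm, and $J_t$ applied to the contribution of $\psi_2$. For $\psi_1$ we use
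\begin{equation}\label{Jid}
J_t\big(A_1^\pm e^{\pm ix\xi-it\xi^2}\big)=\big(\mp iA_1^\pm\partial_\xi+2it\,\partial_xA_1^\pm\big)e^{\pm ix\xi-it\xi^2}.
\end{equation}
The first term is integrated by parts in $\xi$ and bounded by Lemma \ref{kernel}. The second, summed over $\pm$, has just been bounded.

For the second estimate, let $u\in C_c^\infty$; such functions are dense, and $\tilde u(0)=0$. By \eqref{Jid} and the symmetry of $J_t$, the function $\partial_\xi(e^{it\xi^2}\int u\overline{\psi_1})$ is a sum of adjoints of operators as in Lemma \ref{kernel}, applied to $J_tu$, $t\jx^{-4}u$ and $u$. In $\partial_\xi(e^{it\xi^2}\int\bar u\overline{\psi_2})$ a factor $t\xi$ appears. Integrating by parts in $x$ bounds this term by $t\|u\|_-$.
\end{proof}

\subsection{Local decay}
\begin{lemma}\label{ld}
If $0\le a<\frac s2+\frac14$, then $\big\|t^a\|\wF^{-1}(e^{-it\Omega}h)\|_-\big\|_{L^2_t(1,\infty)}\lesssim\|h\|_{D^s}$.
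\end{lemma}
\begin{proof}
Let $h_k$, $k\in\mathbb Z$, be the smooth dyadic piece of $h$ at $\xi\sim2^k$. Fix $x$ and $j\in\{0,1\}$, and let $I_k(t)=\jx^{-2}\int e^{-it\xi^2}h_k\partial_x^j\psi\,d\xi$. Plancherel's theorem in $t$, with dual variable $\xi^2$, together with \eqref{vanish} and \eqref{ibp}, gives
$$\|I_k\|_{L^2_t}\lesssim2^{k/2}\|h_k\|_2,\qquad\|tI_k\|_{L^2_t}\lesssim2^{-k/2}\|h_k\|_{H^1}.$$
By Hardy's inequality, $2^{-k}\|h_k\|_2+\|h_k\|_{H^1}\lesssim\|h\|_{D^1}$. Interpolation yields
$$\||t|^sI_k\|_{L^2_t}\lesssim2^{k(\frac12-s)}\|h\|_{D^s},\qquad\|I_k\|_{L^2_t}\lesssim2^{k(\frac12+s)}\|h\|_{D^s}.$$
Since $a<s$ and $s>\frac12$, the first bound can be summed over $k\ge0$. For $k<0$, H\"older's inequality gives $\||t|^aI_k\|_{L^2_t}\lesssim2^{k(\frac12+s-2a)}\|h\|_{D^s}$, which is summable. It remains to integrate in $x$.
\end{proof}

\subsection{Localized sources}
\begin{lemma}\label{src}
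Let $h(t)=\int_1^te^{i\tau\Omega}\tilde R(\tau)\,d\tau$, $1\le q<2$ and $0\le a<\frac s2+\frac14$. On any interval $[1,T]$,
$$\sup_t\|h(t)\|_{D^s}+\big\|t^a\|\wF^{-1}(e^{-it\Omega}h(t))\|_-\big\|_{L^2_t}\lesssim\big\|t^s\|R\|_+\big\|_{L^q_t}.$$
\end{lemma}
\begin{proof}
By \eqref{vanish} and an integration by parts, $|[R_1,R_2](\xi)|\lesssim\min(\xi,\xi^{-1})(\|R_1\|_++\|R_2\|_+)$. Since $\langle\xi\rangle^2\min(\xi,\xi^{-1})^2\lesssim\xi$, Plancherel's theorem in time gives
$$\Big\|\langle\xi\rangle\int e^{i\tau\Omega}\tilde R\,d\tau\Big\|_2\lesssim\big\|\|R\|_+\big\|_{L^2_\tau}.$$
The $\xi$ derivative of the integral is $2i\xi\int\tau e^{i\tau\Omega}\tilde R\,d\tau+\int e^{i\tau\Omega}\partial_\xi\tilde R\,d\tau$. We bound the first term as above, and the second by $\int\|R\|_+d\tau$. Both are $\lesssim\|\tau\|R\|_+\|_{L^2_\tau}$. By interpolation, $\|h(t)\|_{D^s}$ obeys the stated bound with $q=2$. It does so with $q=1$ by Lemma \ref{vf} and \eqref{emb}, hence for all intermediate $q$. Lemma \ref{ld} and the Christ--Kiselev lemma give the other bound.
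\end{proof}

The unweighted version below will be used in Section \ref{sec:emit}. Let $\|R\|_*=\|\jx^2R_1\|_2+\|R_2\|_2$.

\begin{lemma}\label{unw}
Let $i\partial_th=\xi^2h+[R_1,R_2]+\rho$ on $[0,T]$, and $\eta=\wF^{-1}(e^{-i\gamma(t)}h)$ with $\gamma$ real. Then, uniformly in $T$,
\begin{align*}
\|\eta\|_{L^6_{t,x}}&\lesssim\|h(0)\|_2+\big\|\|R\|_*\big\|_{L^2_t}+\|\rho\|_{L^1_tL^2},\\
\|h\|_{L^\infty_tL^2}+\big\|\|\eta\|_{\loc}\big\|_{L^2_t}&\lesssim\|h(0)\|_2+\big\|\|R\|_*\big\|_{L^{4/3}_t}+\|\rho\|_{L^1_tL^2}.
\end{align*}
\end{lemma}
\begin{proof}
The homogeneous estimates follow from Lemma \ref{kernel}, and from Plancherel's theorem in time with $|\psi|^2\lesssim\jx\xi$. Since $|[R_1,R_2]|\lesssim\min(\xi,1)\|R\|_*$, we get as before $\|\int e^{i\tau\xi^2}[R_1,R_2]\,d\tau\|_2\lesssim\|\|R\|_*\|_{L^q_\tau}$ for $1\le q\le2$. Conclude by the Christ--Kiselev lemma and Minkowski's inequality.
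\end{proof}

\section{Writing the equations}\label{sec:eq}
Until Section \ref{sec:end} we assume (H1)--(H3) and \eqref{G}. Decreasing $s$ if $s=1$, and increasing $\nu$, we may assume that $s<1$ and $\frac23(s-\frac12)<\nu<s-\frac12$. We set
\begin{equation}\label{exps}
a=\frac{1+\nu}2,\quad\delta=\frac{s-\frac12-\nu}8,\qquad\text{so that}\qquad a+4\delta=\frac s2+\frac14,\quad s-\nu<a.
\end{equation}

\subsection{The first unit of time}
\begin{lemma}\label{short}
The solution exists on $[0,1]$, and $u=v-e^{i\omega_0t}\Phi_{\omega_0}$ satisfies $\|u\|_{L^\infty_tL^2\cap L^4_tL^\infty}+\|u(1)\|_{X^s_1}\lesssim\eps$.
\end{lemma}
\begin{proof}
By \eqref{G}, $|DG(v)|\lesssim1+|v|^4$ and $|D^2G(v)|\lesssim1+|v|^3$. We use Strichartz estimates with sources in $L^1_tL^2$, on finitely many subintervals. They give the first bound, and show that $\mathcal U:u_0\mapsto u(1)$ is Lipschitz on a small ball of $L^2$. Since $J_t=2ite^{ix^2/4t}\partial_xe^{-ix^2/4t}$ and $G$ commutes with phase rotations,
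$$|J_t(G(v)-G(v-u))|\lesssim(1+|u|^4)|J_tu|+(1+|u|^3)|u|.$$
As $J_t$ commutes with $i\partial_t+\partial_x^2$, we obtain $\|\mathcal Uu_0\|_{X^1_1}\lesssim\|u_0\|_{L^{2,1}}$ on the same ball. Now compare $\mathcal Uu_0$ with $\mathcal U(u_0\mathbf 1_{\tau\jx\le1})$. This bounds Peetre's $K$-functional of $\mathcal Uu_0$, at the parameter $\tau$, by $\|\min(1,\tau\jx)u_0\|_2$. Integrating in $\tau$ gives the claim.
\end{proof}

\subsection{Modulation}
For $t\ge1$ write $v=S_{\alpha(t)}+w$, where $\Im\int w\,\overline{\partial_\alpha S_\alpha}=0$. By (H1) and the implicit function theorem, this can be continued as long as $\|w\|_\infty$ and $|\omega-\omega_0|$ are small. By Lemma \ref{short},
$$|\alpha(1)-(\omega_0,0,0,\omega_0)|+\|w(1)\|_{X^s_1\cap L^\infty}\lesssim\eps.$$
With $S=S_{\alpha(t)}$, the radiation solves
\begin{equation}\label{weq}
i\partial_tw+\partial_x^2w+DG(S)w+G(w)+R_1=0,
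\end{equation}
where $R_1=i\,\Mod\cdot\partial_\alpha S+G(S+w)-G(S)-DG(S)w-G(w)$. Let $\ell(t)=\|w(t,\cdot+y(t))\|_-$. When the orthogonality conditions are differentiated, the terms linear in $w$ cancel, because the linearized flow preserves the generalized kernel (see \cite[Section 8]{CG}). Thus
\begin{equation}\label{mod}
|\Mod|\lesssim\int e^{-\beta|x-y|}|w|^2\lesssim\min(\ell^2,\|w\|_\infty\ell).
\end{equation}
The rest of $R_1$ is a smooth function of $(S,w)$ which vanishes at $S=0$, and to second order at $w=0$. Therefore
\begin{equation}\label{R1}
\|R_1(t,\cdot+y(t))\|_+\lesssim\|w\|_\infty\ell.
\end{equation}

\section{The bootstrap argument}\label{sec:boot}
Let $f=e^{-it\partial_x^2}w$ and
$$\mathcal A(T)=\sup_{1\le t\le T}t^{1/2}\|w(t)\|_\infty+\|t^a\ell\|_{L^2(1,T)}.$$

\begin{proposition}\label{boot}
There is $C_0$ with the following property. Let $C_1\ge1$ and $\eps_1=C_1\eps$, with $\eps$ small depending on $C_1$. If $u_0$ is a Schwartz function and $\mathcal A(T)\le\eps_1$, then
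\begin{equation}\label{apriori}
\mathcal A(T)+\sup_{1\le t\le T}t^{-\delta}\|f(t)\|_{L^{2,s}}\le C_0\eps.
\end{equation}
\end{proposition}
\begin{proof}
Implicit constants do not depend on $C_1$ or $T$, and we assume $\eps_1^2\le\eps$.

\step{Control of the modulation parameters.} By \eqref{mod}, $\int_1^Tt^{1+\nu}|\Mod|\,dt\lesssim\eps_1^2$. Let $\underline\alpha(t)$ be the solution of $\Mod=0$ with $\underline\alpha(T)=\alpha(T)$. Integrating backwards from $T$,
\begin{equation}\label{par}
|\omega-\underline\omega|+|p-\underline p|\lesssim\eps_1^2t^{-1-\nu},\qquad|\alpha-\underline\alpha|\lesssim\eps_1^2t^{-\nu}.
\end{equation}
Apply the boost, translation and rotation which turn $S_{\underline\alpha(t)}$ into $e^{i\underline\omega t}\Phi_{\underline\omega}$. The velocity and the translation are $O(\eps)$, so $\|w(1)\|_{X^s_1}$, $\ell$ and $\|f\|_{L^{2,s}}$ change by bounded factors. We now use the linear theory at $\underline\omega$, and set $u=e^{-i\underline\omega t}w$. Then $\ell\sim\|u\|_-$, and by \eqref{weq}, \eqref{R1} and \eqref{par},
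$$\partial_tu=-i\mathcal Lu+iG(u)+iR,\qquad\|R\|_+\lesssim\eps_1t^{-\nu}\ell.$$
Here $R$ also contains $[DG(e^{-i\underline\omega t}S)-DG(\Phi_{\underline\omega})]u$. Since $s-\nu<a$, we can fix $q<2$ such that
\begin{equation}\label{Rq}
\big\|t^s\|R\|_+\big\|_{L^q_t}\lesssim\eps_1^2.
\end{equation}

\step{The discrete spectrum.} By (H3), the orthogonality conditions and \eqref{par},
\begin{equation}\label{disc}
\|u-P_eu\|_+\lesssim\eps_1^2\|u\|_{\loc}.
\end{equation}
Let $h=e^{it\Omega}\tilde u$. Using \eqref{emb} to absorb the discrete part, and Lemma \ref{vf}, we get
\begin{equation}\label{equiv}
\|u\|_{X^s_t}\lesssim\|h\|_{D^s},\qquad\ell\lesssim\|\wF^{-1}(e^{-it\Omega}h)\|_-.
\end{equation}

\step{The cubic term.} Fix $t$, and multiply $G$ by a radial cutoff at the scale $\|u\|_\infty$ which does not change $G(u)$. The resulting map is globally Lipschitz on $L^2$, with constant $O(\|u\|_\infty^2)$. By the chain rule for $J_t$, it multiplies $X^1_t$ norms by at most $O(\|u\|_\infty^2)$. The same is then true of the $K$-functional. Hence
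\begin{equation}\label{cubic}
\|G(u)\|_{X^s_t}\lesssim\|u\|_\infty^2\|u\|_{X^s_t}\lesssim\eps_1^2t^{-1}\|h\|_{D^s}.
\end{equation}

\step{The weighted norm and local decay.} We have $h(t)=h(1)+\int_1^te^{i\tau\Omega}\wF(iG(u)+iR)\,d\tau$. By Lemmas \ref{vf} and \ref{src}, with \eqref{Rq} and \eqref{cubic},
$$\|h(t)\|_{D^s}\lesssim\eps+\eps_1^2\int_1^t\|h(\tau)\|_{D^s}\frac{d\tau}\tau.$$
Gronwall's lemma gives $\|h(t)\|_{D^s}\lesssim\eps t^\delta$, and so $\|f(t)\|_{L^{2,s}}\lesssim\eps t^\delta$ by \eqref{emb}. For the local norm, we apply Lemma \ref{ld} to $h(1)$ and Lemma \ref{src} to $R$. For the cubic term at time $\tau$ we apply Lemma \ref{ld} with exponent $a+2\delta$, noting that $t^a\le\tau^{-2\delta}t^{a+2\delta}$ for $t\ge\tau$. This yields
\begin{equation}\label{ell}
\|t^a\ell\|_{L^2(1,T)}\lesssim\eps+\eps_1^2+\int_1^T\tau^{-2\delta}\eps_1^2\eps\,\tau^{-1+\delta}\,d\tau\lesssim\eps.
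\end{equation}

\step{The pointwise bound.} We return to the original frame and argue as in \cite{HN}. Let $\mathcal V$ be multiplication by $e^{ix^2/4t}$, conjugated by the Fourier transform. It is unitary on $H^s$, and $w=(2it)^{-1/2}e^{ix^2/4t}(\mathcal V\hat f)(x/2t)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{V}
\|(\mathcal V^{\pm1}-1)\phi\|_{L^2\cap L^\infty}\lesssim t^{\frac14-\frac s2}\|\phi\|_{H^s}=t^{-\frac\nu2-4\delta}\|\phi\|_{H^s}.
\end{equation}
Equation \eqref{weq} reads
$$i\partial_t\hat f+\frac L{2t}\mathcal V^{-1}\big(|\mathcal V\hat f|^2\mathcal V\hat f\big)=-e^{it\xi^2}\widehat{R_2},\qquad R_2=DG(S)w+R_1+G(w)-L|w|^2w.$$
We have $\|R_2\|_{L^1\cap L^2}\lesssim\ell+\eps t^{-\frac32+2\delta}$, the last term coming from $|w|^5$. By \eqref{ell}, $\int_t^T\ell\lesssim\eps t^{-\nu/2}$. Since $H^s$ is an algebra, \eqref{V} now gives
\begin{equation}\label{ode}
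i\partial_t\hat f+\frac L{2t}|\hat f|^2\hat f=\rho,\qquad\int_t^T\|\rho\|_{L^2\cap L^\infty}\lesssim\eps t^{-\nu/2}.
\end{equation}
Thus $\|\hat f\|_{L^2\cap L^\infty}\lesssim\eps$, and $\|w\|_\infty\lesssim\eps t^{-1/2}$ by \eqref{V}.
\end{proof}

\section{Modified scattering and end of the proofs}\label{sec:end}

\subsection{Proof of Theorem \ref{thm1}}
A solution with Schwartz data remains a Schwartz function as long as it stays in $L^4_tL^\infty$. So Proposition \ref{boot} and a continuity argument give \eqref{apriori} with $T=\infty$ for such data. Any two solutions satisfy
$$\|v(t)-v'(t)\|_2\le\|v_0-v_0'\|_2\exp\Big(C\int_0^t\big(1+\|v\|_\infty^4+\|v'\|_\infty^4\big)\Big).$$
Hence we may approximate a general $u_0$ by Schwartz functions. The solutions converge in $L^2$ on compact time intervals, so do the parameters, and \eqref{apriori} passes to the limit. Then \eqref{par} and \eqref{ode} hold with $T=\infty$, which gives (i).

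By \eqref{ode}, the function $\hat f\exp(-i\frac L2\int_1^t|\hat f|^2\frac{d\tau}\tau)$ converges in $L^2\cap L^\infty$, at the rate $\eps t^{-\nu/2}$, to some $W_0$. Therefore $\int_1^t|\hat f|^2\frac{d\tau}\tau-|W_0|^2\log t$ converges in $L^\infty$, at the rate $\eps^2t^{-\nu/2}$. Absorbing its limit in the phase of $W_0$ proves (ii).

For fixed $t$, the parameters $\alpha(t)$ and $\hat f(t)\in L^2$ depend continuously on $u_0$. So does $\hat f(t)\in L^\infty$, by interpolation with the bound in $H^s$. Now $\alpha_\infty$ and $W$ are the limits, uniformly in $u_0$, of $(\omega,p,y-2pt,\gamma-(\omega+p^2)t)$ and $\hat fe^{-i\frac L2|\hat f|^2\log t}$. This proves (iii).

\step{General $F$.} Modify $F(r)$ for $r\ge\|\Phi_{\omega_0}\|_\infty^2+1$ so that \eqref{G} holds. If $u_0$ is also small in $H^1$, the solution of the modified equation never reaches this range. This follows from the local theory in $H^1$ for $t\le1$, and from (i) for $t\ge1$.

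\step{Failure at $s=\frac12$.} Let $h$ be smooth, even and supported in $\frac12\le|\xi|\le2$. The function $u(t)=\wF^{-1}(e^{-it\Omega}h)$ solves the linearized equation. By Lemma \ref{kernel} and interpolation, $\|u(0)\|_{H^1\cap L^{2,1/2}}\lesssim\|h\|_{H^{1/2}}$. Apply the supposed estimate to the data $\Phi_{\omega_0}+\eps u(0)$, divide by $\eps$, and let $\eps\to0$ with $t$ fixed. We find $k_t$ in the generalized kernel with
$$\|u(t)-k_t\|_\infty\lesssim t^{-1/2}\|h\|_{H^{1/2}}.$$
Since $u$ is bounded, so is $k_t$, and $k_t(2t)$ is exponentially small. By \eqref{psi} and stationary phase, $(2t)^{1/2}|u(t,2t)|\to|(\mathsf T+\mathsf R)(1)h(1)|=|h(1)|$. Thus $|h(1)|\lesssim\|h\|_{H^{1/2}}$ for all such $h$, which is false. \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $u_0$ be a nonzero Schwartz function, and take data $\Phi_{\omega_0}+u_0+e$ with $\|e\|<\eps_1$. Let $z(t)$ be the coordinates of the internal mode component of $w$, relative to $S_{\alpha(t)}$. We use a basis which is smooth in $\omega$ and orthonormal for the linearized energy. The computation behind \eqref{mod} gives $\dot z=\Lambda(\omega)z+O(\ell^2)$. The matrix $\Lambda$ is skew-symmetric, since the linearized flow conserves this energy. Also, linearizing on $[0,1]$,
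\begin{equation}\label{z1}
z(1)=\mathcal B(e+P_Eu_0)+O(\eps_1^2),
\end{equation}
where $\mathcal B$ is a fixed isomorphism and $P_E$ is the spectral projection on $E$.

Suppose that $\mathcal A(T)\le\eps_1$ and $z(T)=0$. Then $|z(t)|\lesssim\int_t^T\ell^2\lesssim\eps_1^2t^{-2a}$, and $\|e\|\lesssim\eps$ by \eqref{z1}. In the proof of Proposition \ref{boot}, hypothesis (H3) was used only in \eqref{disc}, whose right-hand side now has the extra term $|z|$. This adds $\eps_1^2t^{s-2a}$ and $\eps_1^2t^{-2a}$ to the two bounds in \eqref{equiv}. These terms are harmless, since $2a>1>s$. So \eqref{apriori} holds, and $\|e\|\le C_0\eps$, with $C_0$ independent of $C_1$.

Take $C_1$ large, and let $\mathcal O$ be the open set of $(T,e)\in[1,\infty)\times E$ with $\|e\|<\eps_1$ and $\mathcal A(T)<\eps_1$. By the previous paragraph, the zeros of $(T,e)\mapsto z(T)$ form a compact subset of $\mathcal O$ on each bounded range of $T$. The Brouwer degree of $e\mapsto z(T)$ is therefore independent of $T$. By \eqref{z1} it equals $\pm1$. So there is a zero $e_T$ for every $T$.

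A limit point of $e_T$ as $T\to\infty$ gives a solution satisfying \eqref{apriori} for all times. A general $u_0$ is handled by approximation and a further extraction. Then (i) and (ii) follow as before. \qed

\section{The wave emitted by an internal mode}\label{sec:emit}
From now on $\omega=1$, $\Phi=\Phi_1$, and all solutions are even.

\subsection{The Fermi golden rule and the choice of $F$}
Let $\lambda\in(\frac12,1)$ be a simple internal mode, with real even eigenfunction $(\zeta_1,\zeta_2)$ normalized by $\int(\zeta_1^2-\zeta_2^2)=1$. Set $\zeta=\zeta_1+\zeta_2$, $u_z=z\zeta_1+\bar z\zeta_2$ and $\xi_0=\sqrt{2\lambda-1}$. Define real functions $n_\pm,n_0$, and even functions $\phi_\pm,\phi_0$ of $\xi$, by
$$\tfrac12D^2G(\Phi)(u_z,u_z)=z^2n_++|z|^2n_0+\bar z^2n_-,\qquad\phi_\pm=[n_\pm,n_\mp],\quad\phi_0=[n_0,n_0].$$
The Fermi golden rule is the condition
\begin{equation}\label{FGR}
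\phi_+(\xi_0)\ne0.
\end{equation}
It says that $(n_+,n_-)$ is not orthogonal to the even bounded solution of $\mathcal H\psi=2\lambda\psi$.

We use the following known facts on the pure power $F_0'(r)=r^\sigma$, where $\sigma>1$ is fixed and close to $1$. Hypotheses (H1) and (H2) hold, and the nonzero eigenvalues are one simple pair $\pm\lambda$ as above (Coles and Gustafson \cite{CoGu}; see \cite[Section 2]{CM}). Moreover \eqref{FGR} holds: this is the nonvanishing of the Fermi golden rule constant proved by Cuccagna and Maeda \cite{CM}.

Let $\chi,\theta$ be smooth and nondecreasing, with $\chi=0$ and $\theta(r)=r$ on $[0,1]$, and with $\chi=1$ and $\theta$ constant on $[2,\infty)$. For $L$ large, let $r_L=e^{-L}$ and
$$F'(r)=\chi(r/r_L)\,r^\sigma+Lr_L\,\theta(r/r_L).$$
This $F$ is smooth and satisfies \eqref{G}. We have $F'(r)=Lr$ for $r\le r_L$, and
$$|(r\partial_r)^j(F'-F_0')|\lesssim_jL\min(r,r_L).$$

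By the implicit function theorem in exponentially weighted spaces of even functions, $\Phi$ and $\partial_\omega\Phi$ converge to those of $F_0$ as $L\to\infty$. The soliton equation gives $|\partial_x^j\Phi|\lesssim_j\Phi$ uniformly in $L$. It follows that $V_\pm$ and $D^2G(\Phi)$ converge, with all their derivatives and with an exponential weight. By Section \ref{sec:dft}, all the spectral properties above persist for large $L$, and $\lambda$, $\zeta_j$, $\phi_+(\xi_0)$ converge. Finally, $D^3G(\Phi)$ is $O(1)$, except in a region $|x|\gtrsim L$ where it is $O(L)$. So its integral against $|\zeta_1|^4+|\zeta_2|^4$ is bounded.

In this section, $C$ denotes constants which are independent of $L$, of $\eps$, and of a large parameter $K$. The symbols $\lesssim$, $O$ and $o$ may depend on $L$ and $K$, which are fixed before $\eps\to0$. We set $T=K\eps^{-2}$.

\begin{proposition}\label{emit}
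Consider a sequence of data $\Phi+\eps\zeta+u_1$ as in Theorem \ref{thm3}, with $u_1$ Schwartz and $\eps\to0$. Then $\inf_\gamma\|v(t)-e^{i\gamma}\Phi\|_{H^1}\le C\eps$ for all $t$. Moreover, there are a subsequence and a function $P$, vanishing on $(-\infty,0)$, with $\|P\|_{H^1(0,\infty)}\le C$ and $|P(0^+)|\ge1/C$, such that for every $K$
\begin{equation}\label{train}
\big\|v(T,x)-\eps^2e^{i\xi_0x-i\xi_0^2T}P(2\xi_0K-\eps^2x)\big\|_{L^2(x\ge\xi_0T)}=o(\eps).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{emit}}
\step{Decomposition.} Write $v=e^{i\gamma(t)}(\Phi+u)$ with $\int\partial_\omega\Phi\Im u=0$, and let $\mu=\dot\gamma-1$. Then
\begin{equation}\label{ueq}
i\partial_tu=\mathcal Lu+\mu(\Phi+u)-N,\qquad N=G(\Phi+u)-G(\Phi)-DG(\Phi)u.
\end{equation}
Since $\int\Phi\zeta=0$, conservation of mass gives $|\int\Phi\Re u|\le C\eps^2+\|u\|_2^2$. The coercivity of the linearized energy \cite{We} is uniform in $L$. So conservation of energy and mass gives $\|u\|_{H^1}\le C\eps$ for all times. Differentiating the orthogonality condition,
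$$\mu\int(\Phi+\Re u)\partial_\omega\Phi=\int\Phi\Re u+\int\partial_\omega\Phi\Re N.$$
The spectral decomposition of $u$ is $u=u_z+b\,\partial_\omega\Phi+\eta$, where $\eta=P_eu$ and $z=\int(u\zeta_1-\bar u\zeta_2)$. Altogether,
$$|z|+\|\eta\|_{H^1}\le C\eps,\qquad|b|+|\mu|\le C\eps^2,\qquad z(0)=\eps+O(\eps^2).$$

\step{The radiation.} Let $h=e^{i\gamma}\tilde u$, so that $\|h(0)\|_2\lesssim\eps^2$. We have $\wF(i\Phi)=0$, $\wF(iu)=i[u,\bar u]$ and $[u,\bar u]=\tilde u+[0,2\bar u]$. Hence \eqref{ueq} becomes
$$i\partial_th=\xi^2h+e^{i\gamma}\big([0,2\mu\bar u]-[N,\bar N]\big).$$
By Taylor's formula, $N=\frac12D^2G(\Phi)(u_z,u_z)+N'+N''$, with
$$|N'|\lesssim e^{-\beta|x|}(\eps^3+\eps|\eta|),\qquad|N''|\lesssim|\eta|^3.$$
We work on $[0,T]$. The localized sources are $O(\eps^2)$ in $\|\cdot\|_*$, and $\|N''\|_2\lesssim\eps^3$. The first estimate of Lemma \ref{unw} therefore gives $\|\eta\|_{L^6_{t,x}}\lesssim\eps$. This improves the bound on $N''$ to
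$$\|N''\|_{L^1_tL^2}\lesssim T^{1/2}\|\eta\|_{L^6_{t,x}}^3\lesssim\eps^2.$$
Split $h=h_1+h_2$, and accordingly $\eta=\eta_1+\eta_2$, where
\begin{equation}\label{h1}
h_1=i\int_0^te^{-i(t-t')\xi^2}e^{i\gamma}\big(z^2\phi_++|z|^2\phi_0+\bar z^2\phi_-\big)\,dt'.
\end{equation}
Each $\phi$ is smooth on $[0,\infty)$, rapidly decaying, and zero at $0$. By \eqref{ibp} and van der Corput's lemma, $|\int e^{-it\xi^2}\phi\psi\,d\xi|\le C\jx^2\langle t\rangle^{-3/2}$. Hence $\|\eta_1\|_{\loc}\le C\eps^2$.

Let $Y=\|\|\eta_2\|_{\loc}\|_{L^2(0,T)}$. The second estimate of Lemma \ref{unw} gives
$$\|h_2\|_{L^\infty_tL^2}+Y\lesssim\eps^2+\eps^3T^{3/4}+\eps T^{1/4}Y.$$
Since $\eps T^{1/4}=O(\eps^{1/2})$, we conclude that
\begin{equation}\label{h2}
\|h_2\|_{L^\infty_tL^2}+Y\lesssim\eps^{3/2}.
\end{equation}

\step{The internal mode.} Projecting \eqref{ueq}, and using $\int\Phi\zeta=0$ again, we get
$$i\dot z=\lambda z-c_+z^2-c_0|z|^2-c_-\bar z^2+\mathcal E,\qquad|\mathcal E|\le C\eps^2|z|+O(\eps\|\eta_2\|_{\loc}+\eps^4),$$
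with $|c_\pm|,|c_0|\le C$. The normal form $z'=z+\lambda^{-1}(c_+z^2-c_0|z|^2-\frac13c_-\bar z^2)$ removes the quadratic terms, and $i\dot z'-\lambda z'$ obeys the same bound as $\mathcal E$. In the slow time $\tau=\eps^2t$, set $Z_\eps=\eps^{-1}e^{i\lambda t}z'$ and $\Theta_\eps=\gamma-t$. By \eqref{h2},
$$|\partial_\tau\Theta_\eps|\le C,\qquad|\partial_\tau Z_\eps|\le C|Z_\eps|+e_\eps,\qquad\int_0^Ke_\eps\,d\tau\lesssim T^{1/2}Y+\eps\lesssim\eps^{1/2}.$$
Along a diagonal subsequence, $Z_\eps$ and $\Theta_\eps$ converge locally uniformly on $[0,\infty)$ to Lipschitz functions $Z$ and $\Theta$. The function $Q=e^{i\Theta}Z^2$ satisfies $Q(0)=1$ and $|Q'|\le C|Q|$.

\step{The wave train.} Up to uniform errors $o(\eps^2)$, the three coefficients in \eqref{h1} have the form $\eps^2e^{-i\sigma_0t'}g(\eps^2t')$ with $g$ continuous. The frequencies are $\sigma_0=\xi_0^2$, $-1$ and $-1-2\lambda$, and $g=Q$ in the first case. Such a term contributes
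$$ie^{-iT\xi^2}\phi(\xi)\int_0^Ke^{i\vartheta\tau}g(\tau)\,d\tau,\qquad\vartheta=\eps^{-2}(\xi^2-\sigma_0),$$
to $h_1(T)$. We use $\vartheta$ as the variable of integration, and note that $|\phi|^2/|\xi|$ is bounded. By Plancherel's theorem, the errors and the two terms with $\sigma_0<0$ are $o(\eps)$ in $L^2$. The remaining term concentrates where $\vartheta$ is bounded. With $\kappa=\eps^{-2}(|\xi|-\xi_0)$ and \eqref{h2}, we obtain
$$h(T,\xi)=i\phi_+(\xi_0)e^{-i\xi_0^2T}\int_0^Ke^{-2i\xi_0\kappa(K-\tau)}Q(\tau)\,d\tau+o_{L^2}(\eps).$$
The function $h$ is even. So by \eqref{psi}, up to exponentially small errors in $L^2(x\ge\xi_0T)$,
$$v(T,x)=\frac1{\sqrt{2\pi}}\int_0^\infty h(T,\xi)\big((\mathsf T+\mathsf R)e^{ix\xi}+e^{-ix\xi}\big)\,d\xi.$$
By Fourier inversion, the term with $e^{-ix\xi}$ is supported in $x\le0$ up to $o(\eps)$. The other term gives \eqref{train}, with
$$P(y)=i\sqrt{\pi/2}\;\xi_0^{-1}\phi_+(\xi_0)\,(\mathsf T+\mathsf R)(\xi_0)\,Q(y/2\xi_0),\qquad y\ge0.$$
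Then $|P(0^+)|\ge1/C$ by \eqref{FGR}. Since $\|u\|_2\le C\eps$, \eqref{train} gives $\|P\|_{L^2(0,\xi_0K)}\le C$ for every $K$. Finally $|P'|\le C|P|$. \qed

\section{Persistence of the emitted wave}\label{sec:lax}

\subsection{Jost solutions}
For $q\in L^2(X,\infty)$ and $\Im k>0$, let $m(x,k)$ solve
\begin{equation}\label{ZS}
\partial_xm=\begin{pmatrix}-2ik&q\\-\bar q&0\end{pmatrix}m,\qquad m(+\infty)=(0,1).
\end{equation}
That is, $m_1(x)=-\int_x^\infty e^{2ik(x'-x)}qm_2\,dx'$ and $m_2(x)=1+\int_x^\infty\bar qm_1\,dx'$. The Volterra series converges, is holomorphic in $k$, and is continuous in $q\in L^2$. Let $\mathsf a(k)=m_2(X,k)$. We allow $X=-\infty$, in which case $m_1(X,k)=0$.

\begin{lemma}\label{jost}
\textup{(a)} $|m|$ is nondecreasing in $x$. Moreover $|\mathsf a|\le1$ and $|\mathsf a(k)-1|\le\|q\|_2^2/(2\Im k)$.

\textup{(b)} If $\mathsf a(k)=0$, then $\|q\|_{L^\infty(X,\infty)}\ge\Im k$.

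\textup{(c)} If $\mathsf a(k)=0$ and $\|q\|^2_{L^2(X,X+d)}\le\Im k$, then $|m(X,k)|\le2e^{-2d\Im k}$.

\textup{(d)} Given $M,\kappa>0$, there are $N_0,C_2,\varrho_*>0$ with the following property for every $\eps>0$. If $\|q\|_2^2\le M\eps^2$, $\frac12\kappa\eps^2\le\Im k\le2\kappa\eps^2$ and $|\mathsf a(k)|\le\varrho\le\varrho_*$, then $\mathsf a$ has a zero within distance $C_2\eps^2\varrho^{1/N_0}$ of $k$.
\end{lemma}
\begin{proof}
(a) We have $\partial_x|m|^2=4\Im k\,|m_1|^2$. So $|m|\le1$, and the last bound follows from the integral equations and Young's inequality.

(b) The function $\Psi=e^{ikx}m$ satisfies $\partial_x(|\Psi_1|^2-|\Psi_2|^2)\ge2(\Im k-\|q\|_\infty)|\Psi|^2$. Integrate from $X$ to $\infty$.

(c) Let $n$ solve the same system with $n(X+d)=(0,1)$. By (a), $|n_2(X)|\ge\frac12$. By Liouville's formula,
$$|m_1(X)n_2(X)|=|\det(m,n)(X)|=e^{-2d\Im k}|m_1(X+d)|\le e^{-2d\Im k}.$$

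(d) By scaling, take $\eps=1$. The point $k_*=\Re k+iM$ is at bounded hyperbolic distance from $k$, and $|\mathsf a(k_*)|\ge\frac12$. Factor $\mathsf a=\mathsf a_0\prod b_j$, where the $b_j$ are Blaschke factors and $\mathsf a_0$ is zero free with $|\mathsf a_0|\le1$. By Harnack's inequality, $\log(1/|\mathsf a_0(k)|)\lesssim1$. Also
$$\sum(1-|b_j(k)|^2)\lesssim\sum(1-|b_j(k_*)|^2)\lesssim1.$$
Let $d_0=\inf_j|b_j(k)|$, with $d_0=1$ if there are no zeros. Since $\log(1/\tau)\lesssim(1-\tau^2)\log(2/d_0)$ for $d_0\le\tau\le1$, we get $\log(1/|\mathsf a(k)|)\lesssim\log(2/d_0)$. This is the claim.
\end{proof}

\subsection{The wave train carries an eigenvalue}
\begin{lemma}\label{eig}
Let $P$ vanish on $(-\infty,0)$, with $\|P\|_{H^1(0,\infty)}\le C$ and $|P(0^+)|\ge1/C$. If $\hbar>0$ is small, depending only on $C$, then the function $\mathsf a$ associated with $q(x)=\hbar^{-1}P(-x)$ and $X=-\infty$ has a zero.
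\end{lemma}
\begin{proof}
Suppose not. Then $-\log|\mathsf a|$ is a nonnegative harmonic function, so $-\tau\log|\mathsf a(i\tau)|$ is nondecreasing in $\tau>0$. Letting $\tau\to\infty$ and using Lemma \ref{jost}(a), we see that it is at most $\|q\|_2^2/2$. Take $\tau=\kappa/\hbar$ with $\kappa=2\|P\|_\infty$. Then
\begin{equation}\label{upper}
-\hbar\log|\mathsf a(i\kappa/\hbar)|\le\|P\|_2^2/2\kappa.
\end{equation}
As a function of $y=-x\ge0$, the ratio $\rho=-m_1/m_2$ satisfies
$$\hbar\rho'=-2\kappa\rho+P+\bar P\rho^2,\qquad\rho(0)=0,\qquad-\hbar\log|\mathsf a|=\Re\int_0^\infty\bar P\rho\,dy.$$
The disc $|\rho|\le\frac12$ is invariant. The right-hand side of the equation vanishes at $\rho_0=P/(\kappa+\sqrt{\kappa^2-|P|^2})$, which lies in this disc. Hence
$$\hbar(\rho-\rho_0)'=\big(-2\kappa+\bar P(\rho+\rho_0)\big)(\rho-\rho_0)-\hbar\rho_0'.$$
The coefficient has real part at most $-\kappa$, so $\|\rho-\rho_0\|_2\lesssim\hbar^{1/2}$. Therefore
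$$-\hbar\log|\mathsf a|=\int\big(\kappa-\sqrt{\kappa^2-|P|^2}\big)\,dy+O(\hbar^{1/2})\ge\frac{\|P\|_2^2}{2\kappa}+\frac{\|P\|_4^4}{8\kappa^3}-O(\hbar^{1/2}).$$
The hypotheses bound $\kappa$ above and below, and $\|P\|_4$ below, in terms of $C$. This contradicts \eqref{upper} for small $\hbar$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Fix $L$ so large that Lemma \ref{eig} applies with $\hbar=\sqrt{2/L}$ and the constant $C$ of Proposition \ref{emit}. This fixes $F$. By continuity of the flow in $H^1$, we may assume that $u_1$ is a Schwartz function. By the usual argument by contradiction, it suffices to show that any sequence of data with $\eps\to0$ has a subsequence along which \eqref{nodecay} holds with a fixed $c$. We take the subsequence and the function $P$ of Proposition \ref{emit}. Let $\mathsf k$ be a zero given by Lemma \ref{eig}, and set
$$\kappa=\Im\mathsf k,\qquad k_0=-\xi_0/2+\eps^2\mathsf k.$$

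\step{The Lax pair.} Let $q=\sqrt{L/2}\,v$, and consider the region $t\ge T$, $x\ge\xi_0t/4$. By orbital stability, for small $\eps$ we have $|v|^2\le r_L$ there, and
\begin{equation}\label{M}
\|q(t)\|_{H^1(x\ge\xi_0t/4)}^2\le M\eps^2,
\end{equation}
with $M$ independent of $K$. Thus $i\partial_tq+\partial_x^2q+2|q|^2q=0$ in this region. The solution $m(t,x,k)$ of \eqref{ZS} with potential $q(t)$ then satisfies \cite{ZS}
\begin{equation}\label{laxt}
\partial_tm=\begin{pmatrix}-4ik^2+i|q|^2&2kq+i\partial_xq\\-2k\bar q+i\partial_x\bar q&-i|q|^2\end{pmatrix}m.
\end{equation}
Indeed, the difference of the two sides solves the system in \eqref{ZS} and tends to $0$ as $x\to\infty$, so it vanishes by monotonicity of the modulus.

\step{The initial step.} Multiply $m_1$ by $e^{-i\xi_0x+i\xi_0^2T}$, and use the variable $\eps^2x-2\xi_0K$. By \eqref{train}, the potential then converges in $L^2(-\xi_0K,\infty)$ to that of Lemma \ref{eig}, and $k_0$ becomes $\mathsf k$. The Jost solution of the limiting problem tends to $0$ at $-\infty$, because $\mathsf a(\mathsf k)=0$. Hence there is $\varrho_0=\varrho_0(K)$, tending to $0$ as $K\to\infty$, such that $|m(T,\xi_0T,k_0)|\le\varrho_0$ for small $\eps$.

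\step{The induction.} Let $t_j=4^jT$. We construct $k_j$ such that
\begin{equation}\label{ind}
|k_j-k_0|\le\tfrac12\kappa\eps^2,\qquad|m(t_j,\xi_0t_j,k_j)|\le\varrho_j,\qquad\text{where }\varrho_{j+1}=C_3e^{-c_34^jK}.
\end{equation}
The constants $c_3,C_3$ will depend only on $M,\kappa,\xi_0$. We take $K$ so large that $\varrho_j\le\varrho_*$ for all $j$ and $C_2\sum_{j\ge0}\varrho_j^{1/N_0}\le\kappa/4$.

Assume \eqref{ind} at rank $j$. Cut $[\xi_0t_j/2,\xi_0t_j]$ into $n=\lceil2M/\kappa\rceil$ equal intervals. By \eqref{M}, one of them, $[X,X+d]$, satisfies $\|q(t_j)\|^2_{L^2(X,X+d)}\le\kappa\eps^2/2$. By Lemma \ref{jost}(a), $|m(t_j,X,k_j)|\le\varrho_j$. By (d), the function $m_2(t_j,X,\cdot)$ has a zero $k_{j+1}$ with
$$|k_{j+1}-k_j|\le C_2\eps^2\varrho_j^{1/N_0}.$$
Summing these bounds gives the first inequality of \eqref{ind} at rank $j+1$. By (c) and (a),
\begin{equation}\label{gain}
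|m(t_j,x_0,k_{j+1})|\le2e^{-c_34^jK}\qquad\text{for }x_0\in[\xi_0t_j/4,\xi_0t_j/2],\qquad c_3=\kappa\xi_0/2n.
\end{equation}

We now follow the lines $x(t)=x_0+\frac32\xi_0(t-t_j)$ for $t_j\le t\le t_{j+1}$. They stay in the region $x\ge\xi_0t/4$. Averaging over $x_0$ and using \eqref{M}, we find one of them along which
$$\int_{t_j}^{t_{j+1}}\big(|q|^2+|\partial_xq|^2\big)\,dt\le12M\eps^2/\xi_0.$$
On this line, \eqref{ZS} and \eqref{laxt} give a linear ODE for $m$, with $k=k_{j+1}$. Its off-diagonal entries are $O(|q|+|\partial_xq|)$, and its lower diagonal entry is purely imaginary. The upper diagonal entry has real part
$$(8\Re k+3\xi_0)\Im k\le-\tfrac14\xi_0\kappa\eps^2.$$
Consequently, for an absolute constant $C_4$,
$$\frac d{dt}|m|^2\le-\tfrac12\xi_0\kappa\eps^2|m_1|^2+C_4\big(|q|+|\partial_xq|\big)|m_1||m_2|\le\frac{C_4^2}{\xi_0\kappa\eps^2}\big(|q|^2+|\partial_xq|^2\big)|m|^2.$$
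So $|m|$ grows along the line by a factor which depends only on $M,\kappa,\xi_0$. With \eqref{gain}, this defines $C_3$ and gives
\begin{equation}\label{line}
|m(t,x(t),k_{j+1})|\le\varrho_{j+1}\qquad\text{for }t_j\le t\le t_{j+1}.
\end{equation}
Since $x(t_{j+1})\ge\xi_0t_{j+1}$, Lemma \ref{jost}(a) completes the induction.

\step{Conclusion.} Let $t\ge T$. By \eqref{line} and Lemma \ref{jost}(d), the function $m_2(t,x(t),\cdot)$ has a zero with imaginary part at least $\kappa\eps^2/4$. By Lemma \ref{jost}(b),
$$\|v(t)\|_{L^\infty(x\ge\xi_0t/4)}\ge\sqrt{2/L}\;\kappa\eps^2/4\qquad\text{for all }t\ge K\eps^{-2}.$$
This is \eqref{nodecay}. \qed

\end{document}
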